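\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}{Problem}
\newtheorem*{ntt}{Notation}
\newtheorem{problemA}{Problem}
\renewcommand{\theproblemA}{\Alph{problemA}}

\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathfrak{X}_q}
\newcommand{\Lq}[1]{\|#1\|_{L_q}}

\allowdisplaybreaks

\begin{document}

\title{A Banach space of type 2 without reflexive subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $q>2$ we construct a separable Banach space $\X$ of type $2$ and cotype $q$ all of whose infinite dimensional closed subspaces have non-separable dual. Hence a B-convex space need not contain an infinite dimensional reflexive subspace. The norm is obtained by saturation with averages of growing size, and we analyze it with a quantified $\al$-index similar to that of Kutzarova and Motakis.
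\end{abstract}

\maketitle

\section{Introduction}

A Banach space $X$ has type $s\in(1,2]$, respectively cotype $q\in[2,\infty)$, if there is a constant $C$ such that all finite sequences $(x_i)_i$ in $X$ satisfy
\[
\E\Big\|\sum_i\e_ix_i\Big\|\leq C\Big(\sum_i\|x_i\|^s\Big)^{1/s},\quad\text{respectively}\quad
\Big(\sum_i\|x_i\|^q\Big)^{1/q}\leq C\,\E\Big\|\sum_i\e_ix_i\Big\|.
\]
Here $(\e_i)_i$ are independent random signs, and by Kahane's inequality any other moment may replace the first. A space has some type $s>1$ exactly when it is B-convex, that is, when it does not contain the spaces $\ell_1^n$ uniformly (see \cite{MP}). Such a space contains neither $c_0$ nor $\ell_1$, so each of its unconditional basic sequences spans a reflexive subspace \cite{J1}. It was once expected that the whole space has to be reflexive. James disproved this in \cite{J2}, and he later found a non-reflexive space of type $2$ \cite{J4}. Pisier and Xu \cite{PX} gave such examples with cotype $q$, for any prescribed $q>2$. Their spaces arise from real interpolation and do contain infinite dimensional reflexive subspaces. In the other direction, Gowers \cite{G1} constructed a space with no copy of $c_0$, $\ell_1$, or an infinite dimensional reflexive space, but his space contains the spaces $\ell_1^n$ uniformly. This leaves the hereditary form of the question that James answered.

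\begin{problemA}
\label{main question}
Must every infinite dimensional B-convex Banach space contain an infinite dimensional reflexive subspace? Is this true at least for spaces of type $2$?
\end{problemA}

We do not know where this question first appeared in print. We are aware of no earlier counterexample, even to the stronger assertion that a superreflexive subspace must exist. Further spaces with no copy of $c_0$, $\ell_1$, or a reflexive space were built in \cite{AT}, \cite{AAT}, and \cite{AM1}, and to our knowledge none of them is known to be B-convex. Ferenczi's uniformly convex hereditarily indecomposable space \cite{F} shows that the problem cannot be settled by finding unconditional sequences.

We answer Problem \ref{main question} negatively. For every $q>2$ we construct a separable space $\X$ of type $2$ and cotype $q$ such that every infinite dimensional closed subspace of $\X$ has non-separable dual (Theorem \ref{main theorem}). The exponents cannot be improved, because a space of type $2$ and cotype $2$ is isomorphic to a Hilbert space \cite{Kw}.

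Our construction is related to the work of Kutzarova and Motakis \cite{KM} on saturation under constraints, a method that originates in \cite{OS2} and was developed in \cite{ABM} and elsewhere (see \cite{AM2} for a recent use on trees). They measure by a number, the quantified $\al$-index, how much of a sequence is detected by averages of large size. They also put a coefficient $1/2$ into the norming set. In the upper estimate of \cite[Proposition 3.4]{KM} only one term refers back to the norm being estimated, and this coefficient allows that term to be absorbed. We use a similar absorption, and our index resembles theirs. Our norm is the $\ell_2$-sum of seminorms $u_m$, where $u_m$ records the action of averages of size $2^m$. The recursive part of the definition carries a small coefficient $\eta$. We estimate arbitrary finite arrays of vectors by a non-recursive expression plus a multiple of $\eta$ times the quantity to be bounded. This gives type $2$ and cotype $q$, and it also shows that the quantified $\al$-index of every subspace is at least $1/2$.

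Several other ingredients are borrowed. The averages are formed from disjoint segments of a tree, as in the James tree space \cite{J3}. The tree is produced by a Maurey--Rosenthal coding \cite{MR}, and its infinite branches destroy reflexivity, as in \cite{G1}. Summing over all sizes, and comparing the norm of an array with an $L_q$-valued version of the norm, are ideas of Pisier and Xu \cite{PX} (see also \cite{P}). Their method does not apply as it stands. A vertex of our tree has as many successors as there are functionals in a norming set, and the supremum over these successors involves the norm itself. It is this supremum that the coefficient $\eta$ controls. Finally, the weights in the coding come from the Odell--Schlumprecht distortion of $\ell_2$ \cite{OS1}. The usual long computations with rapidly increasing sequences are not needed, since the upper estimate that they would provide follows from type $2$.

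Section \ref{defsec} contains the construction. In Section \ref{propsec} we prove the estimate for arrays, deduce the type and cotype of $\X$, and then study its subspaces. Apart from classical facts, the construction and its analysis rely on two outside results: Theorem \ref{OS} below and Dvoretzky's theorem.

\section{Definition of the space $\X$}
\label{defsec}

We first prepare a sequence of almost orthogonal seminorms on $\ell_2$. They determine which functionals may follow a given vertex of the tree.

\subsection{Preliminaries}
All spaces are real, and a subspace is always closed and infinite dimensional. The coordinates of $c_{00}$ and $\ell_2$ are indexed by $m=0,1,2,\ldots$, and $e_m^*(x)=x(m)$. Absolute values, powers, and inequalities of sequences are understood coordinatewise. Elements of $c_{00}$ act on $c_{00}$ through the inner product $\langle\cdot,\cdot\rangle$.

Fix $q>2$ and define $p\in(2,q)$ and $\rho>0$ by
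\[
\rho=\frac12-\frac1p=\frac1p-\frac1q.
\]
Choose $\kappa\geq24$ so that
\begin{equation}
\label{kappa}
\sum_{n\in\mathbb{Z}}2^{-\rho|n|}\leq\kappa,\qquad\sum_{l\geq0}(l+2)2^{-2\rho l}\leq\kappa^2,
\end{equation}
and so that Khintchine's inequality $(\E|\sum_i\e_ib_i|^q)^{1/q}\leq\kappa\|b\|_2$ holds. Put
\[
\eta=\frac{1}{24\kappa^6}.
\]

The following is the form in which Odell and Schlumprecht solved the distortion problem. See \cite[Section 3]{OS1} and also \cite[Chapter 13]{BL}.

\begin{thm}[\cite{OS1}]
\label{OS}
There are subsets $C_j$, $j\in\N$, of the unit sphere of $\ell_2$ and numbers $\tau_j\downarrow0$ with the following properties.
\begin{itemize}
\item[(a)] Each $C_j$ is at distance zero from every block subspace of $\ell_2$.
\item[(b)] If $j<j'$, $v\in C_j$, and $v'\in C_{j'}$, then $\langle|v|,|v'|\rangle\leq\tau_j$.
\end{itemize}
\end{thm}

We need a $q$-concave version of the associated seminorms.

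\begin{lem}
\label{seminorms}
There are non-empty sets $D_j$, $j\in\N$, of non-negative vectors in $\ell_2$ such that the seminorms $\|u\|_{(j)}=\sup\{\langle w,|u|\rangle:w\in D_j\}$ satisfy the following.
\begin{itemize}
\item[(i)] $\|u\|_{(j)}\leq\|u\|_2$ and $\|u\|_{(j)}\leq2^{-j}\|u\|_1$.
\item[(ii)] If $J\subset\N$ and $\#J\leq2^l$, then $\sum_{j\in J}\|u\|_{(j)}^2\leq(l+2)\|u\|_2^2$.
\item[(iii)] For every finite family $(z_i)_i$ in $\ell_2$,
\[\Big(\sum_i\|z_i\|_{(j)}^q\Big)^{1/q}\leq\Big\|\Big(\sum_i|z_i|^q\Big)^{1/q}\Big\|_{(j)}.\]
\item[(iv)] For every $j$, every $\de>0$, and every block sequence in $\ell_2$, some finite linear combination $y$ of that sequence has $\|y\|_2=1$ and $\|y\|_{(j)}>1-\de$.
\end{itemize}
\end{lem}

\begin{proof}
Let $r=q/(q-1)$ and $\theta=1-2/q$, so that $1/r=\theta+(1-\theta)/2$. Passing to a subsequence of the sets in Theorem \ref{OS}, we may assume that $\tau_j^\theta\leq2^{-j}$. Every block subspace has a further one on which $\|\cdot\|_\infty\leq2^{-j-1}\|\cdot\|_2$, spanned by sums of $4^{j+1}$ normalized blocks. We may therefore discard from $C_j$ the vectors with $\|v\|_\infty>2^{-j}$ without affecting (a). Let $D_j$ consist of all vectors
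\[
w=\Big(\sum_i\la_i|v_i|^r\Big)^{1/r},
\]
where the sum is finite, $v_i\in C_j$, $\la_i\geq0$, and $\sum_i\la_i=1$. Then (iv) follows from (a).

For such a $w$ put $w_1=\sum_i\la_i|v_i|$ and $w_2=(\sum_i\la_iv_i^2)^{1/2}$. By H\"older's inequality $w\leq w_1^\theta w_2^{1-\theta}\leq w_2$. Since $\|w_2\|_2=1$ and $\|w\|_\infty\leq2^{-j}$, we obtain (i). If $w'\in D_{j'}$ with $j<j'$, then, in the same notation,
\[
\langle w,w'\rangle\leq\langle w_1,w_1'\rangle^\theta\langle w_2,w_2'\rangle^{1-\theta}\leq\tau_j^\theta\leq2^{-j}.
\]
In (ii), the indices $j\leq l$ contribute at most $l\|u\|_2^2$. Choose one vector from $D_j$ for each remaining $j\in J$. Their Gram matrix has at most $2^l$ rows, diagonal entries at most $1$, and other entries in $[0,2^{-l}]$. Its norm is thus at most $2$, so these indices contribute at most $2\|u\|_2^2$.

The left side of (iii) is the supremum of $\sum_i\mu_i\langle w^{(i)},|z_i|\rangle$ over $w^{(i)}\in D_j$ and $\mu_i\geq0$ with $\sum_i\mu_i^r=1$. By H\"older's inequality in each coordinate, this sum is at most
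\[
\Big\langle\Big(\sum_i\mu_i^r(w^{(i)})^r\Big)^{1/r},\Big(\sum_i|z_i|^q\Big)^{1/q}\Big\rangle,
\]
and the first vector belongs to $D_j$.
\end{proof}

Let $\mathbf{Q}$ be the set of elements of $c_{00}$ with rational coordinates, and let $\Sigma$ be the set of finite sequences in $\mathbf{Q}$, including the empty one. Fix an injection $\sigma:\Sigma\to\N$. We call $\sigma(t)$ the weight of $t$. We write $s\preceq t$ if $s$ is an initial part of $t$. For $t=(h_1,\ldots,h_n)$ we put $\Phi_t=h_1+\cdots+h_n$, and $\Phi_\emptyset=0$.

\begin{ntt}
Let $\T\subset\Sigma$ be a tree, i.e., a non-empty set closed under taking initial parts.
\begin{itemize}
\item[(i)] A segment of $\T$ is a pair $s\prec t$ of vertices of $\T$. Its trace is the set $[s,t)=\{b:s\preceq b\prec t\}$. We use the same letter $f$ for the segment and for the functional $\Phi_t-\Phi_s$. Segments are called disjoint if their traces are pairwise disjoint.
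\item[(ii)] An $\al$-average of $\T$ of size $2^m$ is a functional $2^{-m/2}\sum_{i=1}^d\la_if_i$, where $d\leq2^m$, the segments $f_1,\ldots,f_d$ of $\T$ are disjoint, and $\sum_i\la_i^2\leq1$. The supremum of these averages at $x\in c_{00}$ is
\[
a_m^{\T}(x)=\sup\Big(2^{-m}\sum_{i=1}^df_i(x)^2\Big)^{1/2},
\]
with the value $0$ if $\T$ has no segments.
\item[(iii)] The profile of $x$ is the sequence $u^{\T}(x)=(u_m^{\T}(x))_{m\geq0}$, where
\[
u_m^{\T}(x)=\big(x(m)^2+2^{2m/p}a_m^{\T}(x)^2\big)^{1/2}.
\]
\end{itemize}
\end{ntt}

Disjointness is the constraint in this construction: a weight can occur at most once in an average.

\subsection{The space $\X$}
The tree and the functionals that label its edges are built together.

\begin{defn}
Let $\T_0=\{\emptyset\}$. Given $\T_n$, put
\[
W_j^n=\big\{h\in\mathbf{Q}:|h(x)|\leq\eta\|u^{\T_n}(x)\|_{(j)}\text{ for all }x\in c_{00}\big\},
\]
and let $\T_{n+1}$ consist of all $(h_1,\ldots,h_k)\in\Sigma$ with $h_i\in W^n_{\sigma(h_1,\ldots,h_{i-1})}$ for $1\leq i\leq k$. These sets increase with $n$. Put $\T=\bigcup_n\T_n$ and $W_j=\bigcup_nW_j^n$, and write $a_m$, $u_m$, $u$ for $a_m^{\T}$, $u_m^{\T}$, $u^{\T}$. The space $\X$ is the completion of $c_{00}$ under the norm
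\[
\|x\|=\|u(x)\|_2=\Big(\sum_{m\geq0}x(m)^2+\sum_{m\geq0}2^{2m/p}a_m(x)^2\Big)^{1/2}.
\]
\end{defn}

The next lemma shows that all these quantities are finite and identifies the seminorm induced by $W_j$.

\begin{lem}
\label{implicit}
For $x\in c_{00}$ we have $\|x\|_2\leq\|x\|\leq2\|x\|_1$ and
\begin{equation}
\label{fixed point}
\sup\{h(x):h\in W_j\}=\eta\|u(x)\|_{(j)}\qquad(j\in\N).
\end{equation}
\end{lem}

\begin{proof}
Put $\Lambda_n=\|u^{\T_n}(x)\|_1$, so that $\Lambda_0=\|x\|_1$. A segment of $\T_{n+1}$ is a sum of functionals, one from $W^n_{\sigma(b)}$ for each $b$ in its trace. Since $\sigma$ is injective, Lemma \ref{seminorms}(i) gives, for disjoint segments $(f_i)_i$ of $\T_{n+1}$,
\[
\sum_i|f_i(x)|\leq\eta\sum_j\|u^{\T_n}(x)\|_{(j)}\leq\eta\Lambda_n.
\]
Hence $u_m^{\T_{n+1}}(x)\leq|x(m)|+2^{-\rho m}\eta\Lambda_n$, and by \eqref{kappa}
\[
\Lambda_{n+1}\leq\|x\|_1+\kappa\eta\Lambda_n\leq\|x\|_1+\Lambda_n/2.
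\]
Thus $\Lambda_n\leq2\|x\|_1$ for all $n$. As $u^{\T_n}(x)$ increases coordinatewise to $u(x)$, the first assertion follows, and so does the inequality $\leq$ in \eqref{fixed point}.

For the converse let $c<\eta\|u(x)\|_{(j)}$. There are $n,M\in\N$, $w\in D_j$, and $\al$-averages $g_m$ of $\T_n$ of size $2^m$, $0\leq m\leq M$, together with scalars satisfying $\mu_m^2+\nu_m^2\leq1$, such that
\[
h=\eta\sum_{m=0}^Mw(m)\big(\mu_me_m^*+\nu_m2^{m/p}g_m\big)
\]
has $h(x)>c$. Every functional of this form satisfies $|h(y)|\leq\eta\|u^{\T_n}(y)\|_{(j)}$ for all $y$. The segments themselves lie in $\mathbf{Q}$. After an arbitrarily small admissible change of the scalars $\mu_m,\nu_m$ and of the coefficients in the $g_m$, we therefore have $h\in\mathbf{Q}$. Then $h\in W_j^n$.
\end{proof}

\begin{rem}
\label{basic}
The map $x\mapsto u(x)\in\ell_2$ is $1$-Lipschitz. Hence $e_m^*$, $a_m$, and $u_m$ extend to $\X$, and the formulas defining $a_m$, $u_m$, and the norm, as well as \eqref{fixed point}, remain valid there. We will also use the following immediate facts.
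\begin{itemize}
\item[(i)] Every segment of $\T$ has norm at most $1$ in $\X^*$, because $a_0(x)\leq\|x\|$. In particular $\|\Phi_t\|\leq1$ for $t\in\T$.
\item[(ii)] If $h,h'\in W_j$, then $(h-h')/2\in W_j$.
\item[(iii)] The immediate successors of $t\in\T$ are the sequences $t^\frown h$ with $h\in W_{\sigma(t)}$. All these $h$ satisfy $|h(x)|\leq N_t(x)$, where
\[N_t(x)=\eta\|u(x)\|_{(\sigma(t))}.\]
\end{itemize}
\end{rem}

\section{Properties of the space $\X$}
\label{propsec}

We begin with the index, then prove the main estimate, and finally apply that estimate inside an arbitrary subspace.

\subsection{The quantified $\al$-index}
In \cite[Definition 3.2]{KM} the index is attached to a block sequence, and it measures the action of sums of averages whose sizes tend to infinity. In $\X$ such sums are recorded by the tail of the profile, and it is convenient to attach the index to a subspace.

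\begin{defn}
The quantified $\al$-index of a subspace $Y$ of $\X$ is
\[
\tilde\al(Y)=\inf_{m\in\N}\ \sup\Big\{\Big(\sum_{k\geq m}u_k(x)^2\Big)^{1/2}:x\in Y,\ \|x\|\leq1\Big\}.
\]
\end{defn}

It would not suffice to know that the index is positive. The proof of Theorem \ref{main theorem} passes to subspaces infinitely many times and needs the same lower bound each time.

\subsection{Arrays of vectors in $\X$}
By an array we mean a function $G:\Omega\to\X$, where $\Omega$ is a finite set equipped with a finite measure. For a real function $\varphi$ on $\X$, we write $\Lq{\varphi(G)}$ for the norm of $\varphi\circ G$ in $L_q(\Omega)$. Put
\begin{align*}
A_m(G)&=\sup\Big(2^{-m}\sum_{i=1}^d\Lq{f_i(G)}^2\Big)^{1/2},\\
[G]&=\Big(\sum_{m\geq0}\Lq{e_m^*(G)}^2+\sum_{m\geq0}2^{2m/p}A_m(G)^2\Big)^{1/2},\\
U(G)&=\Big(\sum_{m\geq0}\Lq{u_m(G)}^2\Big)^{1/2},
\end{align*}
where the supremum runs over all families of $d\leq2^m$ disjoint segments of $\T$. Since $\Omega$ is finite, $U(G)<\infty$. Since $q\geq2$, Minkowski's inequality gives
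\begin{equation}
\label{minkowski}
\Big(\int_\Omega\|G\|^q\Big)^{1/q}\leq U(G).
\end{equation}
In $U(G)$ the segments may depend on the point of $\Omega$, whereas in $[G]$ they may not. We will show that $[G]$ nevertheless dominates $U(G)$. The first step is a chaining argument on the tree.

\begin{lem}
\label{chaining}
Let $G$ be an array and let $(\de_l)_{l\geq0}$ be non-negative numbers such that, for every $l$,
\begin{itemize}
\item[(a)] among any $2^l$ disjoint segments of $\T$ there is one with $\Lq{f(G)}\leq\de_l$, and
\item[(b)] among any $2^l$ distinct vertices of $\T$ there is one with $\Lq{N_t(G)}\leq\de_l$.
\end{itemize}
Then for every $k\geq0$
\[
2^{k/p}\Lq{a_k(G)}\leq24\sum_{l\geq0}2^{-\rho|k-l|}2^{l/p}\de_l.
\]
\end{lem}

\begin{proof}
By monotone convergence it suffices to estimate $a_k^{\T'}$ for a finite tree $\T'\subset\T$. All vertices and segments below belong to $\T'$. The meet of two vertices is their longest common initial part. Fix $L\geq1$ with $\#\T'\leq2^L$.

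\emph{Step 1.} There are sets $\emptyset=B_0\subset B_1\subset\cdots\subset B_L=\T'$, each closed under meets, such that $\#B_l\leq8\cdot2^l$ and
\begin{equation}
\label{unmarked}
\begin{aligned}
\Lq{f(G)}&\leq\de_l&&\text{if the trace of $f$ misses $B_l$,}\\
\Lq{N_t(G)}&\leq\de_l&&\text{if $t\notin B_l$.}
\end{aligned}
\end{equation}

For $l=0$ this is the hypothesis, and for $l=L$ there is nothing to check. Let $0<l<L$ and consider the segments with $\Lq{f(G)}>\de_l$. Choose one whose first vertex is as long as possible, mark this vertex, discard all segments whose trace contains it, and repeat. A remaining trace that meets the chosen trace must contain the marked vertex, so the chosen segments are disjoint. By (a), fewer than $2^l$ vertices are marked. Mark also the vertices with $\Lq{N_t(G)}>\de_l$, of which there are fewer than $2^l$ by (b). At most $4\cdot2^l$ vertices are marked at the stages $1,\ldots,l$ together. Let $B_l$ be their closure under meets. In a tree, this operation at most doubles the cardinality.

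\emph{Step 2.} Let $b\in B_{l+1}\setminus B_l$. Let $b^-$ be the shortest vertex $\preceq b$ such that $[b^-,b)$ misses $B_l$. If $B_l$ contains extensions of $b$, then the meet of all of them belongs to $B_l$ and properly extends $b$. We call this meet $b^+$. Otherwise we put $b^+=b$. Define the following function on $\Omega$:
\[
Z_b=|(\Phi_b-\Phi_{b^-})(G)|+|(\Phi_{b^+}-\Phi_b)(G)|+N_b(G).
\]
Both $[b^-,b)$ and $[b,b^+)$ miss $B_l$, so \eqref{unmarked} gives
\begin{equation}
\label{Z}
\Lq{Z_b}\leq3\de_l.
\end{equation}

We claim that for every segment $f=\Phi_t-\Phi_s$ there is a set $F\subset[s,t)$, with at most two points in each $B_{l+1}\setminus B_l$, such that
\begin{equation}
\label{chain}
|f(G)|\leq\sum_{b\in F}Z_b\quad\text{on }\Omega.
\end{equation}
Let $l_0$ be the largest index for which $[s,t)$ misses $B_{l_0}$. For $l_0<l\leq L$ let $s_l$ and $t_l$ be the first and the last point of $[s,t)\cap B_l$, and let $F$ consist of all these points. The only possible members of $F$ in $B_{l+1}\setminus B_l$ are $s_{l+1}$ and $t_{l+1}$. We have
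\[
s=s_L\preceq\cdots\preceq s_{l_0+1}\preceq t_{l_0+1}\preceq\cdots\preceq t_L\prec t,
\]
and $t$ is an immediate successor of $t_L$. Write $f$ as the sum of the increments of $\Phi$ along this chain. The non-trivial steps are of four kinds.
\begin{itemize}
\item If $b=s_{l+1}\neq s_l$ with $l>l_0$, then $b\notin B_l$ and $b^+=s_l$. The increment is $\Phi_{b^+}-\Phi_b$.
\item If $b=s_{l_0+1}\neq c=t_{l_0+1}$, then $b^-=c^-$. The increment is $(\Phi_c-\Phi_{c^-})-(\Phi_b-\Phi_{b^-})$.
\item If $b=t_{l+1}\neq t_l$ with $l>l_0$, then $b\notin B_l$ and $b^-$ is an immediate successor of $t_l$. By Remark \ref{basic}(iii), the increment at $G$ has modulus at most $N_{t_l}(G)+|(\Phi_b-\Phi_{b^-})(G)|$.
\item The last increment at $G$ has modulus at most $N_{t_L}(G)$.
\end{itemize}
Each of the three summands of each $Z_b$, $b\in F$, is used at most once. This proves \eqref{chain}.

\emph{Step 3.} Let $f_1,\ldots,f_d$ be disjoint segments with $d\leq2^k$. The corresponding sets $F$ are disjoint, and their union meets $B_{l+1}\setminus B_l$ in a set $E_l$ of at most $2^{k+1}$ points. By \eqref{chain} and the triangle inequality in $\ell_2^d$,
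\[
\Big(\sum_{i=1}^df_i(G)^2\Big)^{1/2}\leq\sqrt2\sum_{l<L}\Big(\sum_{b\in E_l}Z_b^2\Big)^{1/2}.
\]
For $l\leq k$ we enlarge $E_l$ to $B_{l+1}\setminus B_l$, and for $l>k$ we apply H\"older's inequality first. This removes the dependence on the segments and shows that, on $\Omega$,
\[
a_k^{\T'}(G)\leq\sqrt2\cdot2^{-k/2}\sum_{l\leq k}\Big(\sum_bZ_b^2\Big)^{1/2}+2\cdot2^{-k/q}\sum_{l>k}\Big(\sum_bZ_b^q\Big)^{1/q}.
\]
Here $l<L$, and the inner sums run over $b\in B_{l+1}\setminus B_l$, so they have at most $16\cdot2^l$ terms. Take $L_q$-norms and use \eqref{Z}, with Minkowski's inequality in the first sum. We obtain
\[
\Lq{a_k^{\T'}(G)}\leq24\sum_{l\leq k}2^{(l-k)/2}\de_l+24\sum_{l>k}2^{(l-k)/q}\de_l.
\]
Multiplying by $2^{k/p}$ and recalling the definition of $\rho$ completes the proof.
\end{proof}

The next proposition plays the role of \cite[Proposition 3.4]{KM}. Its first inequality isolates the recursive term, and its second results from absorbing that term.

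\begin{prop}
\label{main estimate}
For every array $G$ and every set $I$ of non-negative integers,
\begin{equation}
\label{split}
\Big(\sum_{k\in I}2^{2k/p}\Lq{a_k(G)}^2\Big)^{1/2}\leq\kappa\Big(\sum_{k\in I}R_k(G)^2\Big)^{1/2}+\kappa^3\eta\,U(G),
\end{equation}
where $R_k(G)=\sum_{l\geq0}2^{-\rho|k-l|}2^{l/p}A_l(G)$. Moreover,
\begin{equation}
\label{absorbed}
U(G)\leq3\kappa^2[G].
\end{equation}
\end{prop}

\begin{proof}
Let $z=(\Lq{u_m(G)})_{m\geq0}$, so that $\|z\|_2=U(G)$. Lemma \ref{seminorms}(iii) gives $\Lq{N_t(G)}\leq\eta\|z\|_{(\sigma(t))}$ for every $t\in\T$. Distinct vertices have distinct weights. Hence, by Lemma \ref{seminorms}(ii), any set $D$ of $2^l$ vertices satisfies
\[
2^{-l}\sum_{t\in D}\Lq{N_t(G)}^2\leq\eta^2(l+2)2^{-l}U(G)^2.
\]
Lemma \ref{chaining} therefore applies with
\[
\de_l=A_l(G)+\eta(l+2)^{1/2}2^{-l/2}U(G),
\]
and it yields
\[
2^{k/p}\Lq{a_k(G)}\leq24R_k(G)+24\eta\,U(G)\sum_{l\geq0}2^{-\rho|k-l|}(l+2)^{1/2}2^{-\rho l}.
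\]
By \eqref{kappa} and Young's convolution inequality, the last sum has norm at most $\kappa^2$ in $\ell_2$ as a function of $k$. Since $24\leq\kappa$, this proves \eqref{split}.

Young's inequality also gives $\sum_kR_k(G)^2\leq\kappa^2\sum_l2^{2l/p}A_l(G)^2$. Now use $u_k\leq|e_k^*|+2^{k/p}a_k$ and apply \eqref{split} with all indices:
\begin{align*}
U(G)&\leq\Big(\sum_k\Lq{e_k^*(G)}^2\Big)^{1/2}+\kappa^2\Big(\sum_l2^{2l/p}A_l(G)^2\Big)^{1/2}+\kappa^3\eta\,U(G)\\
&\leq\sqrt2\,\kappa^2[G]+\frac12U(G).
\end{align*}
As $U(G)$ is finite, \eqref{absorbed} follows.
\end{proof}

Type and cotype come from two different choices of the array.

\begin{cor}
\label{type cotype}
For all $x_1,\ldots,x_n\in\X$,
\[
\frac{1}{3\kappa^2}\Big(\sum_{i=1}^n\|x_i\|^q\Big)^{1/q}\leq\Big(\E\Big\|\sum_{i=1}^n\e_ix_i\Big\|^2\Big)^{1/2}\leq3\kappa^3\Big(\sum_{i=1}^n\|x_i\|^2\Big)^{1/2}.
\]
\end{cor}

\begin{proof}
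Let $G=\sum_i\e_ix_i$, viewed as an array on $\{-1,1\}^n$ with the uniform probability. For each functional $f$ we have $\Lq{f(G)}^2\leq\kappa^2\sum_if(x_i)^2$. Thus $A_m(G)^2\leq\kappa^2\sum_ia_m(x_i)^2$, and
\begin{equation}
\label{rademacher}
[G]\leq\kappa\Big(\sum_{i=1}^n\|x_i\|^2\Big)^{1/2}.
\end{equation}
The right inequality follows from \eqref{minkowski} and \eqref{absorbed}.

Next let $H(i)=x_i$, an array on $\{1,\ldots,n\}$ with the counting measure. For each functional $f$ we have $\Lq{f(H)}^2\leq\sum_if(x_i)^2=\E f(G)^2$. Thus $A_m(H)^2\leq\E\,a_m(G)^2$ and $[H]^2\leq\E\|G\|^2$. The left inequality follows from \eqref{minkowski} and \eqref{absorbed}, applied to $H$.
\end{proof}

\subsection{Subspaces of $\X$}
In \cite[Proposition 3.8]{KM}, sequences of positive index are produced by summing many vectors. We use random sums in a Euclidean subspace for the same purpose.

\begin{prop}
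\label{index}
Every subspace $Y$ of $\X$ satisfies $\tilde\al(Y)\geq1/2$.
\end{prop}

\begin{proof}
Otherwise there is $m$ such that $\sum_{k\geq m}u_k(x)^2\leq\|x\|^2/4$ for all $x\in Y$. Let $Y_0$ be the intersection of $Y$ with the kernels of $e_0^*,\ldots,e_{m-1}^*$. Then
\begin{equation}
\label{head}
\frac34\|x\|^2\leq\sum_{k<m}2^{2k/p}a_k(x)^2\qquad(x\in Y_0).
\end{equation}
Given $n$, Dvoretzky's theorem \cite{D} provides $x_1,\ldots,x_n\in Y_0$ with
\[
\|b\|_2\leq\Big\|\sum_{i=1}^nb_ix_i\Big\|\leq2\|b\|_2\qquad(b\in\mathbb{R}^n).
\]
Let $G_n=\sum_i\e_ix_i$, with the uniform probability on the signs. Then $\|G_n\|\geq\sqrt n$ at every point. By \eqref{rademacher} and \eqref{absorbed},
\[
[G_n]\leq2\kappa\sqrt n\qquad\text{and}\qquad\kappa^3\eta\,U(G_n)\leq6\kappa^6\eta\sqrt n=\frac{\sqrt n}{4}.
\]
Now \eqref{head}, Minkowski's inequality, and \eqref{split} give
\begin{equation}
\label{contradiction}
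\frac{\sqrt3}{2}\sqrt n\leq\kappa\sum_{k<m}R_k(G_n)+\frac{\sqrt n}{4}.
\end{equation}

Each segment $f$ has norm at most $1$, so $\sum_if(x_i)^2\leq4$ and $\Lq{f(G_n)}\leq2\kappa$. Hence $A_l(G_n)\leq2\kappa$ for every $l$. We also have $2^{l/p}A_l(G_n)\leq[G_n]\leq2\kappa\sqrt n$. For each fixed $k$, therefore,
\[
\frac{R_k(G_n)}{\sqrt n}\leq2\kappa\sum_{l\geq0}2^{-\rho|k-l|}\min\Big\{\frac{2^{l/p}}{\sqrt n},1\Big\}.
\]
The right side tends to $0$ as $n\to\infty$, by dominated convergence. This contradicts \eqref{contradiction}.
\end{proof}

The index bounds from below the action of every weight, with a constant that does not depend on the weight.

\begin{prop}
\label{all weights}
For every subspace $Y$ of $\X$ and every $j\in\N$,
\[
\sup\{h(x):h\in W_j,\ x\in Y,\ \|x\|\leq1\}\geq\frac{\eta}{3\kappa^3}\,\tilde\al(Y).
\]
\end{prop}

\begin{proof}
Let $0<\theta<\tilde\al(Y)$ and $0<\de<1$. By the definition of the index, we can choose $x_1,x_2,\ldots$ in the unit ball of $Y$ and finite intervals $M_1<M_2<\cdots$ such that the restriction $y_k$ of $u(x_k)$ to $M_k$ has $\|y_k\|_2>\theta$. Lemma \ref{seminorms}(iv) gives a finite linear combination $y=\sum_kb_ky_k$ with $\|y\|_2=1$ and $\|y\|_{(j)}>1-\de$. Note that $\|b\|_2\leq1/\theta$.

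Put $G=\sum_k\e_kb_kx_k$. If $m\in M_k$, then averaging first over the signs other than $\e_k$ shows that $\E\,u_m(G)\geq|b_k|u_m(x_k)=|y(m)|$. Thus $\E\,u(G)\geq|y|$. The seminorm $\|\cdot\|_{(j)}$ is convex and monotone on non-negative vectors, so
\[
\E\|u(G)\|_{(j)}\geq\|y\|_{(j)}>1-\de.
\]
On the other hand, $\E\|G\|\leq3\kappa^3/\theta$ by Corollary \ref{type cotype}. For some choice of signs we therefore have
\[
\|u(G)\|_{(j)}>\frac{(1-\de)\theta}{3\kappa^3}\|G\|,
\]
and in particular $G\neq0$. Apply \eqref{fixed point} to $G/\|G\|$, and let $\de\to0$ and $\theta\to\tilde\al(Y)$.
\end{proof}

\subsection{Conclusion}
Every vertex of the tree can now be extended inside any given subspace, and this makes the dual of that subspace large.

\begin{thm}
\label{main theorem}
For every $q>2$, the separable Banach space $\X$ has type $2$ and cotype $q$, and every infinite dimensional closed subspace of $\X$ has non-separable dual. In particular, $\X$ has no infinite dimensional reflexive subspace.
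\end{thm}

\begin{proof}
The type and cotype are given by Corollary \ref{type cotype}. Let $Y$ be a subspace, put $\gamma=\eta/(7\kappa^3)$, and consider
\[
K=\{\Phi_t|_Y:t\in\T\}.
\]
By Remark \ref{basic}(i), $K$ lies in the unit ball of $Y^*$. We claim that every point of $K$ is the weak$^*$ limit of a sequence of points of $K$ at distance greater than $\gamma/2$ from it.

Fix $t\in\T$ and let $j=\sigma(t)$. Apply Propositions \ref{index} and \ref{all weights} to finite codimensional subspaces of $Y$ to choose, recursively, $h_n\in W_j$ and $x_n$ in the unit ball of $Y$ with
\[
h_n(x_n)>\gamma\qquad\text{and}\qquad h_i(x_n)=0\quad\text{for }i<n.
\]
The $h_n$ are bounded and $\X$ is separable, so after passing to a subsequence they converge weak$^*$. The functionals $g_n=(h_{n+1}-h_n)/2$ are then weak$^*$ null and satisfy $g_n(x_{n+1})>\gamma/2$. By Remark \ref{basic}(ii) and (iii), $t^\frown g_n\in\T$. The restrictions to $Y$ of $\Phi_{t^\frown g_n}=\Phi_t+g_n$ prove the claim.

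Suppose that $Y^*$ is separable. Then the weak$^*$ closure $\overline K$ is covered by countably many closed balls of radius $\gamma/4$. These balls are weak$^*$ closed and $\overline K$ is weak$^*$ compact. By Baire's theorem one of the balls contains a non-empty relatively weak$^*$ open subset of $\overline K$. This subset meets $K$, so by the claim it contains two points at distance greater than $\gamma/2$, which is impossible. Finally, a separable reflexive space has separable dual, so $Y$ is not reflexive.
\end{proof}

\begin{cor}
For every $q>2$ there is a hereditarily indecomposable Banach space with a Schauder basis that has type $2$ and cotype $q$ and contains no shrinking basic sequence.
\end{cor}

\begin{proof}
The space $\X$ contains neither $c_0$ nor $\ell_1$ and has no reflexive subspace. By \cite{J1} it contains no unconditional basic sequence. Gowers' dichotomy \cite{G2} then provides a hereditarily indecomposable subspace, and we take the span of a basic sequence in it. A shrinking basic sequence would span a subspace with separable dual.
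\end{proof}

The coefficient $\eta$ has to tend to $0$ as $q$ decreases to $2$, so our construction gives a different space for each $q$. We do not know whether a single space can approach the Hilbertian exponents on both sides.

\begin{problem}
Let $X$ be an infinite dimensional Banach space that has type $s$ and cotype $q$ for all $1<s<2<q<\infty$. Must $X$ contain an infinite dimensional reflexive subspace?
\end{problem}

\begin{thebibliography}{AAT}

\bibitem[AAT]{AAT} S. A. Argyros, A. D. Arvanitakis, and A. G. Tolias, \emph{Saturated extensions, the attractors method and hereditarily James tree spaces}, Methods in Banach space theory, London Math. Soc. Lecture Note Ser. 337, Cambridge Univ. Press, 2006, 1--90.

\bibitem[ABM]{ABM} S. A. Argyros, K. Beanland, and P. Motakis, \emph{Strictly singular operators in Tsirelson like spaces}, Illinois J. Math. 57 (2013), 1173--1217.

\bibitem[AM1]{AM1} S. A. Argyros and P. Motakis, \emph{A dual method of constructing hereditarily indecomposable Banach spaces}, Positivity 20 (2016), 625--662.

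\bibitem[AM2]{AM2} S. A. Argyros and P. Motakis, \emph{Explicitly defined norms on $JT_*$ spaces}, arXiv:2609.31276.

\bibitem[AT]{AT} S. A. Argyros and A. Tolias, \emph{Methods in the theory of hereditarily indecomposable Banach spaces}, Mem. Amer. Math. Soc. 170 (2004), no. 806.

\bibitem[BL]{BL} Y. Benyamini and J. Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol. 1}, Amer. Math. Soc. Colloq. Publ. 48, 2000.

\bibitem[D]{D} A. Dvoretzky, \emph{Some results on convex bodies and Banach spaces}, Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960), 1961, 123--160.

\bibitem[F]{F} V. Ferenczi, \emph{A uniformly convex hereditarily indecomposable Banach space}, Israel J. Math. 102 (1997), 199--225.

\bibitem[G1]{G1} W. T. Gowers, \emph{A Banach space not containing $c_0$, $\ell_1$ or a reflexive subspace}, Trans. Amer. Math. Soc. 344 (1994), 407--420.

\bibitem[G2]{G2} W. T. Gowers, \emph{An infinite Ramsey theorem and some Banach-space dichotomies}, Ann. of Math. 156 (2002), 797--833.

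\bibitem[J1]{J1} R. C. James, \emph{Bases and reflexivity of Banach spaces}, Ann. of Math. 52 (1950), 518--527.

\bibitem[J2]{J2} R. C. James, \emph{A nonreflexive Banach space that is uniformly nonoctahedral}, Israel J. Math. 18 (1974), 145--155.

\bibitem[J3]{J3} R. C. James, \emph{A separable somewhat reflexive Banach space with nonseparable dual}, Bull. Amer. Math. Soc. 80 (1974), 738--743.

\bibitem[J4]{J4} R. C. James, \emph{Nonreflexive spaces of type 2}, Israel J. Math. 30 (1978), 1--13.

\bibitem[KM]{KM} D. Kutzarova and P. Motakis, \emph{Asymptotically symmetric spaces with hereditarily non-unique spreading models}, arXiv preprint, February 2019.

\bibitem[Kw]{Kw} S. Kwapie\'n, \emph{Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients}, Studia Math. 44 (1972), 583--595.

\bibitem[MP]{MP} B. Maurey and G. Pisier, \emph{S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach}, Studia Math. 58 (1976), 45--90.

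\bibitem[MR]{MR} B. Maurey and H. P. Rosenthal, \emph{Normalized weakly null sequence with no unconditional subsequence}, Studia Math. 61 (1977), 77--98.

\bibitem[OS1]{OS1} E. Odell and Th. Schlumprecht, \emph{The distortion problem}, Acta Math. 173 (1994), 259--281.

\bibitem[OS2]{OS2} E. Odell and Th. Schlumprecht, \emph{On the richness of the set of $p$'s in Krivine's theorem}, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995, 177--198.

\bibitem[P]{P} G. Pisier, \emph{Martingales in Banach spaces}, Cambridge Stud. Adv. Math. 155, Cambridge Univ. Press, 2016.

\bibitem[PX]{PX} G. Pisier and Q. Xu, \emph{Random series in the real interpolation spaces between the spaces $v_p$}, Geometrical aspects of functional analysis (1985/86), Lecture Notes in Math. 1267, Springer, 1987, 185--209.

\end{thebibliography}

\end{document}
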